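# Inference for principal components via complex multipliers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sample eigenvalues and eigenvectors are biased in high dimension. For Gaussian data the bias has a simple form, and efficient inference is known to be possible when the effective rank is $o(n)$. This work removes Gaussianity. We consider arbitrary sub-Gaussian data, whose principal component scores may be dependent, and reweight the observations by complex multipliers with mean one and vanishing higher moments. The resampled spectra give asymptotically normal estimators and asymptotically exact confidence intervals for eigenvalues and for linear functionals of eigenvectors. Spectral gaps may vanish and no logarithmic factor is lost. A single resample estimates a whole eigenvector at the rate of the Gaussian minimax lower bound, including cases where ordinary PCA is inconsistent.

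## 1 Introduction

### 1.1 Background

Let $X_1,\dots,X_n$ be independent copies of a centered vector $X\in\mathbb R^d$. Its covariance $\Sigma$ has eigenvalues $\lambda_1\ge\dots\ge\lambda_d>0$ and eigenvectors $u_1,\dots,u_d$. Principal component analysis (PCA) estimates them by those of $\widehat\Sigma=n^{-1}\sum_iX_iX_i^\top$. For Gaussian data in fixed dimension, Anderson (1963) showed that the estimates are asymptotically normal. The squared error of the $k$-th eigenvector then has asymptotic mean
$$\theta=\frac1n\sum_{j\ne k}\frac{\lambda_j\lambda_k}{(\lambda_j-\lambda_k)^2}.\tag{1.1}$$

In high dimension the bias can dominate, and the literature treats it in three ways.

- **Gaussian structure.** Koltchinskii and Lounici (2016) showed that the bias of a spectral projector is essentially a scalar shrinkage. Koltchinskii, Löffler and Nickl (2020) estimated $\langle a,u_k\rangle$ efficiently when the gap is of order $\|\Sigma\|$ and the effective rank $\mathbf r(\Sigma)=\operatorname{tr}\Sigma/\|\Sigma\|$ is $o(n)$. Li, Cai, Poor and Chen (2021) allow small gaps in spiked models.
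- **Conditions that make the bias negligible.** Jirak and Wahl (2020, 2023) cover general distributions when a relative rank is small compared with $\sqrt n$. Wahl (2019) relaxes this condition for sub-Gaussian data.
- **Taylor corrections.** Koltchinskii and Li (2023) debias smooth functionals for $\mathbf r(\Sigma)\le n^\alpha$, $\alpha<1$. Chang and Kuchibhotla (2026) bring such expansions within logarithmic factors of $d=o(n)$. For eigenvectors, this approach needs a pilot whose operator norm error is below the gap.

To our knowledge, it has remained open whether the Gaussian theory holds for general sub-Gaussian data. This includes efficient inference throughout $\mathbf r(\Sigma)=o(n)$, and attainability of the rate (1.1) when gaps are small.

A related work is the analysis of eigenspace tests by Silin and Fan (2020). They study the projector of a reweighted covariance $n^{-1}\sum_iw_iX_iX_i^\top$ and measure its perturbation on the scale of $\Sigma$. Their key observation is that only the off-diagonal block of the projector, taken relative to the target eigenspace, is of first order. Resampling therefore has to reproduce only that block. Like them, we calibrate by resampling that block, with weights whose law also cancels the bias.

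### 1.2 Contributions

The main obstacle is dependence among the scores $\langle u_j,X\rangle$. It makes the bias depend on direction, and the bias can exceed the gap. Our results are as follows.

- We introduce complex multipliers under which the resolvent of the reweighted covariance is nearly a martingale, for every sub-Gaussian distribution.
- We obtain asymptotically normal estimators and asymptotically exact intervals when $\theta+k/n\to0$. For gaps of order $\|\Sigma\|$, this follows from $\mathbf r(\Sigma)=o(n)$.
- We estimate $u_k$ with risk at most $C_p\{\theta+(k/n)^p\}$ for every $p$ and every spectrum. The term $\theta$ is optimal. We also give an example with $\theta\asymp n^{-1/3}$ in which the leading sample eigenvector is orthogonal to $u_1$.
- We obtain intervals for coefficients of a misspecified linear regression when $d=o(n)$.

### 1.3 Structure of the paper

Section 2 formulates the problem and Section 3 describes the procedure. Section 4 states its properties, and Section 5 applies it to regression. Section 6 compares it with other work. The main proofs are in Section 7. Appendix A lists the results we borrow, and Appendix B proves two lemmas.

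### 1.4 Notations

We write $|\cdot|$ for the Euclidean norm, and $\|\cdot\|$, $\|\cdot\|_F$, $\|\cdot\|_*$ for the spectral, Frobenius and nuclear norms. The $L^s$ norm of a random variable is $\|\cdot\|_s$. The symbol $^\top$ denotes transposition without conjugation, and $^*$ on a vector or matrix denotes the conjugate transpose. Constants in $\lesssim$ depend only on the parameters $K$ and $p$ introduced below. In asymptotic statements $K$ is fixed, while $d$, $k$ and the law of $X$ may depend on $n$.

## 2 Setup and statistical problem

### 2.1 Setup

Let $d\ge2$, and fix $k$ such that $\lambda_k$ is simple. Put $u=u_k$, $P^\perp=I-uu^\top$ and
$$g=\min_{j\ne k}|\lambda_j-\lambda_k|,\qquad \delta=\tfrac12\min(g,\lambda_k),\qquad R_k=\sum_{j\ne k}\frac{u_ju_j^\top}{\lambda_k-\lambda_j}.$$
The role of effective dimension divided by sample size is played by
$$\bar\theta=\theta+k/n.$$

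### 2.2 Statistical problem

We want to estimate $u$, and to give estimates and confidence intervals for a scalar target $T$. The targets and their classical influence functions are
$$T=\lambda_k,\quad\psi(x)=\langle u,x\rangle^2-\lambda_k;\qquad\qquad T=\langle a,u\rangle,\quad\psi(x)=\langle u,x\rangle\langle R_ka,x\rangle.$$
In both cases $\mathbb E\psi(X)=0$, and we set $\sigma^2=\mathbb E\psi(X)^2/n$. For the second target and Gaussian data, $\sigma^2$ equals
$$\sigma_a^2=\frac{\lambda_k}{n}|\Sigma^{1/2}R_ka|^2.$$

The sign of $u$ is fixed by a reference unit vector $u^\circ$, possibly data-dependent, such that $\langle u^\circ,u\rangle\ge1/2$ with probability tending to one. Theorem 4.2 supplies such a vector, up to the unavoidable choice of sign.

## 3 Resampling procedure

**Definition 3.1.** A *complex multiplier* is $w=2e^{\mathrm i\phi}$, where $\phi$ has density $(1+\cos\phi)/(2\pi)$ on $(-\pi,\pi]$.

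The Fourier coefficients of this density give $\mathbb Ew=1$ and $\mathbb Ew^m=0$ for all $m\ge2$. Since $|w|=2$, it follows that $\operatorname{Var}(\operatorname{Re}w)=1$. Summing a geometric series gives
$$\mathbb E\,\frac{w}{1-wq}=1\qquad\text{for every complex }|q|<1/2.\tag{3.1}$$

Given independent multipliers $w_1,\dots,w_n$, independent of the data, define
$$\widetilde\Sigma=\frac1n\sum_{i=1}^nw_iX_iX_i^\top,\qquad\bar w=\frac1n\sum_{i=1}^nw_i.$$
The matrix $\widetilde\Sigma$ is complex symmetric, but not Hermitian.

**Algorithm 1.** The inputs are the data, the index $k$, a level $\alpha$ and a number of draws $N$.

1. Draw the multipliers and form $\widetilde\Sigma$.
2. Let $\tilde\lambda$ be its $k$-th largest eigenvalue in modulus. Let $\tilde v$ be a corresponding eigenvector with $\tilde v^\top\tilde v=1$ and $\operatorname{Re}\,\tilde v^\top u^\circ\ge0$.
3. Record $T^*=\operatorname{Re}(\tilde\lambda/\bar w)$ or $T^*=\operatorname{Re}(a^\top\tilde v)$, according to the target.
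4. Repeat $N$ times, and let $\widehat Q_\beta$ be the empirical $\beta$-quantile of the records. Return the estimate $\widehat T=\widehat Q_{1/2}$ and the interval $[\widehat Q_{\alpha/2},\widehat Q_{1-\alpha/2}]$.

To estimate the whole eigenvector, take one draw and let $\tilde u$ be a leading unit eigenvector of the real symmetric matrix $\operatorname{Re}(\tilde v\tilde v^*)$. This does not require $u^\circ$. Any quantity that is undefined for a given draw is assigned an arbitrary value.

## 4 Theoretical properties

### 4.1 Assumptions

**Assumption 4.1 (Tails).** For some $K\ge1$, the vector $Z=\Sigma^{-1/2}X$ satisfies $\mathbb Ee^{\langle v,Z\rangle}\le e^{K^2|v|^2/2}$ for all $v\in\mathbb R^d$.

No independence between coordinates is required, and neither is concentration of $|X|$.

**Assumption 4.2 (Non-degeneracy).** $\mathbb E\psi(X)^2$ is positive and at least a fixed positive multiple of its value under $\mathcal N(0,\Sigma)$.

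### 4.2 Validity

**Theorem 4.1 (Normality and coverage).** Let Assumptions 4.1 and 4.2 hold, with $\bar\theta\to0$ and $N\to\infty$. For the target $\langle a,u\rangle$, assume in addition that
$$|\langle a,u\rangle|\,\frac{\lambda_k}{\delta}\sqrt{\frac{\bar\theta}{n}}=o(\sigma_a).\tag{4.1}$$
Then
$$\widehat T-T=\frac1n\sum_{i=1}^n\psi(X_i)+o_P(\sigma),\qquad\frac{\widehat T-T}{\sigma}\Rightarrow\mathcal N(0,1),$$
and $\mathbb P(\widehat Q_{\alpha/2}\le T\le\widehat Q_{1-\alpha/2})\to1-\alpha$ for every $\alpha\in(0,1)$.

**Remark 4.1.** Suppose that $g$ and $\lambda_k$ are of order $\|\Sigma\|$. Then $\theta\le\lambda_k\operatorname{tr}\Sigma/(ng^2)$ and $k\le\operatorname{tr}\Sigma/\lambda_k$, so $\bar\theta=O(\mathbf r(\Sigma)/n)$. If also $|a|=1$ and $n\sigma_a^2$ is bounded below, (4.1) follows from $\bar\theta\to0$. Thus $\mathbf r(\Sigma)=o(n)$ suffices. This is the setting of Koltchinskii, Löffler and Nickl (2020) with Gaussianity removed. For Gaussian data, our asymptotic variance equals their efficiency bound.

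### 4.3 Optimality

**Theorem 4.2 (Risk).** Under Assumption 4.1, for every integer $p\ge2$ and all $n,d,k,\Sigma$,
$$\mathbb E\sin^2\angle(\tilde u,u_k)\le C(K,p)\min\{1,\ \theta+(k/n)^p\}.$$

The matching lower bound is included for completeness. For $k=1$ it is due to Wahl (2021), whose equivariance argument we follow.

**Proposition 4.3.** Let $\Lambda=\operatorname{diag}(\lambda_1,\dots,\lambda_d)$. For every estimator $\hat u$, possibly randomized and possibly depending on $\Lambda$,
$$\sup_{O\text{ orthogonal}}\mathbb E_{\mathcal N(0,O\Lambda O^\top)}\sin^2\angle(\hat u,Oe_k)\ge\tfrac14\min(1,\theta).$$

Consequently, among sub-Gaussian laws with a given spectrum, the minimax risk has order $\min(1,\theta)$ whenever $\theta\ge(k/n)^p$ for a fixed $p$. In particular, $\theta\to0$ is necessary for consistent estimation of $u_k$. Ordinary PCA does not attain this rate.

**Proposition 4.4 (Failure of PCA).** There is a sequence of laws satisfying Assumption 4.1 with $K^2=2$, and having $k=1$ and $\theta\asymp n^{-1/3}$, such that the leading eigenvector of $\widehat\Sigma$ is orthogonal to $u_1$ with probability tending to one.

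## 5 Application to linear regression

Write $X=(W,Y)$ with $W\in\mathbb R^{d-1}$, and let $\Sigma_W=\mathbb EWW^\top$. The projection parameter is $b=\Sigma_W^{-1}\mathbb EWY$. We do not assume that $\mathbb E[Y\mid W]$ is linear or that the errors are homoscedastic. For the target $T=c^\top b$, the influence function is
$$\psi(X)=c^\top\Sigma_W^{-1}W\,(Y-b^\top W).$$
Run Algorithm 1 with the record $T^*=\operatorname{Re}(c^\top\tilde b)$, where $\tilde b$ solves
$$\sum_iw_iW_i(Y_i-W_i^\top\tilde b)=0.$$

**Theorem 5.1.** Under Assumptions 4.1 and 4.2, the conclusions of Theorem 4.1 hold for $T=c^\top b$ whenever $d=o(n)$ and $N\to\infty$.

Chang, Kuchibhotla and Rinaldo (2023) reach $d=o(n^{2/3})$ with a first-order correction, and Chang and Kuchibhotla (2026) reach $d=o(n)$ up to logarithmic factors. Those works allow heavier tails than Assumption 4.1.

## 6 Discussion

### 6.1 Why complex multipliers?

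Adding an observation with weight $w$ changes a resolvent $G$ by
$$\frac{w}{1-wq}\cdot\frac{GXX^\top G}{n},\qquad q=\frac{X^\top GX}{n}.$$
For $w=1$, the observation effectively receives weight $1/(1-q)$. With Gaussian data $q$ is nearly constant, so this is a common rescaling. With dependent scores $q$ may be correlated with $XX^\top$, and different directions are rescaled differently. Identity (3.1) removes the factor in expectation, whatever the value of $|q|<1/2$.

Several earlier ideas are related. Imaginary noise is used for debiasing Gaussian measurement error by Stefanski (1989). Chen, Cheng and Fan (2021) showed that asymmetry reduces eigenvalue bias. Our moment conditions delete terms with repeated observations, as do the U-statistics of Robins, Li, Tchetgen and van der Vaart (2008) and Kong and Valiant (2017). The proof draws on resolvent martingales (von Soosten and Warzel, 2019) and on control of rank-one updates (Srivastava and Vershynin, 2013).

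### 6.2 Comparison with previous works

Let $\mathbf r_k=\lambda_k/g+\sum_{j\ne k}\lambda_j/|\lambda_j-\lambda_k|$ be the relative rank. It satisfies $n\theta\le(\lambda_k/g)\mathbf r_k\le\mathbf r_k^2$. The table lists the main spectral condition of each approach.

| Work | Data | Condition |
|---|---|---|
| Jirak and Wahl (2020, 2023) | finite moments | $\mathbf r_k^2\ll n$ |
| Wahl (2019) | sub-Gaussian | $(\lambda_k/g)\mathbf r_k\ll n$ |
| Koltchinskii, Löffler and Nickl (2020) | Gaussian | $g\asymp\Vert\Sigma\Vert$, $\mathbf r(\Sigma)\ll n$ |
| Koltchinskii and Li (2023) | sub-Gaussian | $g\asymp\Vert\Sigma\Vert$, $\mathbf r(\Sigma)\le n^\alpha$ |
| This work | sub-Gaussian | $n\theta+k\ll n$ |

A recent preprint (arXiv:2612.16989) separates the common effect of the complementary spectrum of $\widehat\Sigma$ from the perturbation governing its leading directions. Proposition 4.4 shows that, with dependent scores, this effect need not be common to those directions.

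Our results concern simple eigenvalues and sub-Gaussian tails. We do not treat multiple eigenvalues or heavy tails, and we do not claim that (4.1) or the term $(k/n)^p$ is sharp.

## 7 Main proofs

### 7.1 Key ingredients and outline of the proof

Put $E=\widetilde\Sigma-\Sigma$, $R(z)=(z-\Sigma)^{-1}$ and $\widetilde G(z)=(z-\widetilde\Sigma)^{-1}$. The first lemma linearizes $\widetilde G$, even when $\|E\|$ is much larger than the distance from $z$ to the spectrum. Contour integration then gives the blocks of the projector. The second lemma turns a linear expansion into an interval. Both are proved in Appendix B.

**Lemma 7.1 (Resolvent).** Let Assumption 4.1 hold and fix an integer $p\ge2$. Let $\mathcal C$ be a union of at most three circles with radii at most $2\ell$, or let $\mathcal C=\{0\}$ and $\ell=0$. Choose $0<\Delta_j\le\min\{\operatorname{dist}(\lambda_j,\mathcal C),\lambda_j+\ell\}$ and put
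$$\vartheta=\frac1n\Big(1+\sum_{j=1}^d\frac{\lambda_j(\lambda_j+\ell)}{\Delta_j^2}\Big).$$
If $\vartheta\le c(K,p)$, there is an event $\mathcal G$ with $\mathbb P(\mathcal G^c)\lesssim\vartheta^p$ and the following properties.

(i) On $\mathcal G$, the matrix $\widetilde\Sigma$ has no eigenvalue on $\mathcal C$. Each circle encloses equally many eigenvalues of $\widetilde\Sigma$ and of $\Sigma$, counted with algebraic multiplicity.

(ii) For every $z\in\mathcal C$ and all deterministic matrices $L,L'$ with $d$ columns,
$$\Big\|\mathbf 1_{\mathcal G}\big\|L(\widetilde G-R-RER)L'^\top\big\|_F\Big\|_p\lesssim\sqrt{\frac\vartheta n}\;\|LR\Sigma^{1/2}\|_F\,\|L'R\Sigma^{1/2}\|_F.$$

**Lemma 7.2 (Quantiles).** Suppose that $\mathbb E\psi(X)=0$ and $\mathbb E\psi(X)^4=O((n\sigma^2)^2)$. Suppose also that, jointly over the data and one draw,
$$T^*-T=\frac1n\sum_i\operatorname{Re}(w_i)\,\psi(X_i)+o_P(\sigma).\tag{7.1}$$
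If $N\to\infty$, then the conclusions of Theorem 4.1 hold.

For all three targets, the fourth moment condition follows from Assumptions 4.1 and 4.2 by Hölder's inequality.

### 7.2 Blocks of the resampled projector

Apply Lemma 7.1 with $\ell=\lambda_k$ and the circles
$$\Gamma=\{|z-\lambda_k|=\delta\},\qquad\Gamma_\pm=\{|z|=\lambda_k\pm\delta\}.$$
Take $\Delta_k=\delta$ and $\Delta_j=|\lambda_j-\lambda_k|/2$ for $j\ne k$.

The quantity $\lambda_j(\lambda_j+\lambda_k)$ is at most $2\lambda_j\lambda_k$ for $j>k$, and at most $(\lambda_j-\lambda_k)^2+3\lambda_j\lambda_k$ for $j<k$. Moreover $\lambda_k^2/\delta^2\lesssim1+n\theta$, because $g\le\lambda_k/2$ forces the nearest eigenvalue to be at least $\lambda_k/2$. Hence $\vartheta\lesssim\bar\theta$. Assume for now that $\vartheta\le c(K,p)$.

On $\mathcal G$, exactly $k-1$ eigenvalues of $\widetilde\Sigma$ lie outside $\Gamma_+$. Exactly one lies between $\Gamma_-$ and $\Gamma_+$, and it is the one inside $\Gamma$. This eigenvalue is therefore $\tilde\lambda$, and it is simple. Its Riesz projector is symmetric and has rank one, so
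$$\widetilde P=\frac1{2\pi\mathrm i}\oint_\Gamma\widetilde G(z)\,dz=\tilde v\tilde v^\top.$$

For $z\in\Gamma$ and any deterministic $L$,
$$\|u^\top R\Sigma^{1/2}\|_F=\sqrt{\lambda_k}/\delta,\qquad\|LP^\perp R\Sigma^{1/2}\|_F\le2\|LR_k\Sigma^{1/2}\|_F.$$
The residue at $\lambda_k$ of $u^\top RERu$ is zero, that of $P^\perp RERu$ is $R_kEu$, and that of $(z-\lambda_k)u^\top RERu$ is $u^\top Eu$. Write $\mu=u^\top\widetilde Pu$. Integrating Lemma 7.1(ii) over $\Gamma$ and using Minkowski's inequality gives
$$\|\mathbf 1_{\mathcal G}(\mu-1)\|_p\lesssim\sqrt{\vartheta/n}\;\lambda_k/\delta\lesssim\vartheta,\tag{7.2}$$
$$\big\|\mathbf 1_{\mathcal G}\,|L(P^\perp\widetilde Pu-R_kEu)|\big\|_p\lesssim\sqrt{\vartheta\lambda_k/n}\;\|LR_k\Sigma^{1/2}\|_F,\tag{7.3}$$
$$\big\|\mathbf 1_{\mathcal G}\{(\tilde\lambda-\lambda_k)\mu-u^\top Eu\}\big\|_p\lesssim\lambda_k\sqrt{\vartheta/n}.\tag{7.4}$$

The vector $R_kEu=n^{-1}\sum_iw_i\langle u,X_i\rangle R_kX_i$ is an average of independent centered terms. By Cauchy–Schwarz and (A.2),
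$$\mathbb E|LR_kEu|^2\lesssim\frac{\lambda_k}{n}\|LR_k\Sigma^{1/2}\|_F^2.\tag{7.5}$$
The right side equals $\theta$ for $L=I$, and $\sigma_a^2$ for $L=a^\top$.

### 7.3 Proof of Theorem 4.2

If $\vartheta>c(K,p)$, then $\theta+(k/n)^p\gtrsim1$ and the claim is trivial. Otherwise let $\mathcal G'=\mathcal G\cap\{|\mu-1|\le1/2\}$. By (7.2) and Markov's inequality, $\mathbb P(\mathcal G'^c)\lesssim\vartheta^p$.

On $\mathcal G'$, the unit vector $v=\widetilde Pu/|\widetilde Pu|$ is a multiple of $\tilde v$, and $|\widetilde Pu|\ge|\mu|\ge1/2$. The matrix $\tilde u\tilde u^\top$ is a nearest rank-one orthogonal projector to $\operatorname{Re}(vv^*)$. Thus
$$\|\tilde u\tilde u^\top-uu^\top\|_F\le2\|vv^*-uu^\top\|_F=2\sqrt2\,|P^\perp v|\le4\sqrt2\,|P^\perp\widetilde Pu|.$$
Now (7.3) and (7.5) with $L=I$ give
$$\mathbb E\sin^2\angle(\tilde u,u)\lesssim\theta+\vartheta^p\lesssim\theta+\theta^p+(k/n)^p.$$
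This is the claim when $\theta\le1$. For $\theta>1$ the claim is trivial. ∎

### 7.4 Proof of Theorem 4.1

Take $p=2$. Since $\vartheta\to0$, we have $\mathbb P(\mathcal G')\to1$. It suffices to verify (7.1).

*Eigenvalue.* We have $u^\top Eu=O_P(\lambda_k/\sqrt n)$, $\mu=1+o_P(1)$ and $\bar w=1+O_P(n^{-1/2})$. By (7.4),
$$\frac{\tilde\lambda}{\bar w}-\lambda_k=u^\top Eu-\lambda_k(\bar w-1)+o_P\Big(\frac{\lambda_k}{\sqrt n}\Big)=\frac1n\sum_iw_i\psi(X_i)+o_P(\sigma).$$

*Linear functional.* On $\mathcal G'$, using the principal square root, one of $\pm\tilde v$ equals
$$\widetilde Pu/\sqrt\mu=\sqrt\mu\,u+P^\perp\widetilde Pu/\sqrt\mu.$$
This vector is $u+o_P(1)$ in norm, so the sign rule selects it with probability tending to one. By (7.2), (7.3) and (7.5) with $L=a^\top$,
$$a^\top\tilde v-\langle a,u\rangle=a^\top R_kEu+O_P\Big(\sqrt\vartheta\,\sigma_a+|\langle a,u\rangle|\frac{\lambda_k}{\delta}\sqrt{\frac\vartheta n}\Big).$$
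The leading term is $n^{-1}\sum_iw_i\psi(X_i)$. The remainder is $o_P(\sigma)$ by (4.1) and Assumption 4.2.

Taking real parts proves (7.1) in both cases. ∎

### 7.5 Proof of Proposition 4.3

Let $O$ be Haar distributed and independent of the data. Apply $\hat u$ to $OX_1,\dots,OX_n$, and set $F=O^\top\hat u\hat u^\top O$. Under $\mathcal N(0,\Lambda)$, the number $r=\mathbb E(1-F_{kk})$ is the Haar average of the risks of $\hat u$.

Let $D=\mathbb EF$ under this law. Under $\mathcal N(0,Q\Lambda Q^\top)$, with $Q$ orthogonal, the mean of $F$ is $QDQ^\top$. Take $Q$ to be a rotation in the $(k,j)$ plane. At angle zero, the derivative of $(QDQ^\top)_{kj}$ is $\pm(D_{kk}-D_{jj})$, and the Fisher information is $n(\lambda_k-\lambda_j)^2/(\lambda_k\lambda_j)$. The Cramér–Rao inequality gives
$$\mathbb EF_{kj}^2\ge(D_{kk}-D_{jj})^2\,\frac{\lambda_k\lambda_j}{n(\lambda_k-\lambda_j)^2}.$$
Since $F$ is a rank-one projector, $\sum_{j\ne k}F_{kj}^2\le1-F_{kk}$ and $D_{jj}\le r$ for $j\ne k$. If $r\le1/4$, then $D_{kk}-D_{jj}\ge1/2$, and summing over $j$ gives $r\ge\theta/4$. ∎

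### 7.6 Proof of Proposition 4.4

Let $g=n^{-1/3}$ and $m=\lceil2n^{2/3}\rceil$. Take independent $\zeta\sim\mathrm{Bernoulli}(1/2)$, a uniform sign $\varepsilon$, and $\xi$ uniform on $\{\pm1\}^m$. Define
$$X=\big(\sqrt{2(1+g)}\,\zeta\varepsilon,\ \sqrt2\,(1-\zeta)\varepsilon,\ (1-\zeta)\xi\big).$$
Then $\Sigma=\operatorname{diag}(1+g,1,\frac12,\dots,\frac12)$, so $\theta\asymp1/(ng^2)+m/n\asymp n^{-1/3}$. Conditioning on $\zeta$ verifies Assumption 4.1 with $K^2=2$.

Because $\zeta(1-\zeta)=0$, the matrix $\widehat\Sigma$ is block diagonal. Its first block is $\widehat\Sigma_{11}=1+g+O_P(n^{-1/2})$. In the other block, $\widehat\Sigma_{22}=1+O_P(n^{-1/2})$. The vector $h=(\widehat\Sigma_{j2})_{j\ge3}$ has conditionally independent coordinates given the $\zeta_i$. Chebyshev's inequality gives
$$|h|^2=(1+o_P(1))\,m/n=(2+o_P(1))\,g.$$
Compress this block to the span of $e_2$ and $h$. Its top eigenvalue is at least
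$$\tfrac12\Big(\widehat\Sigma_{22}+\sqrt{\widehat\Sigma_{22}^2+4|h|^2}\Big)=1+(2+o_P(1))\,g.$$
With probability tending to one this exceeds $\widehat\Sigma_{11}$. The leading eigenvector is then orthogonal to $e_1=u_1$. ∎

### 7.7 Proof of Theorem 5.1

Put $\tau^2=\mathbb E(Y-b^\top W)^2$ and $a=(c,c^\top b)$. Then
$$\Sigma^{-1}e_d=(-b,1)/\tau^2,\qquad\Sigma^{-1}a=(\Sigma_W^{-1}c,0),\qquad a^\top\Sigma^{-1}e_d=0.$$
Apply Lemma 7.1 with $\mathcal C=\{0\}$ and $\Delta_j=\lambda_j$, so that $\vartheta=(d+1)/n\to0$. Part (ii) gives $e_d^\top\widetilde\Sigma^{-1}e_d=\tau^{-2}(1+o_P(1))$ and
$$-a^\top\widetilde\Sigma^{-1}e_d=\frac1{n\tau^2}\sum_iw_i\psi(X_i)+O_P\Big(\sqrt{\frac\vartheta n}\;\frac{|\Sigma_W^{-1/2}c|}{\tau}\Big).$$
By block inversion, $c^\top(\tilde b-b)=-a^\top\widetilde\Sigma^{-1}e_d\big/e_d^\top\widetilde\Sigma^{-1}e_d$. The Gaussian value of $\mathbb E\psi(X)^2$ is $\tau^2|\Sigma_W^{-1/2}c|^2$. Assumption 4.2 therefore gives (7.1), and Lemma 7.2 applies. ∎

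## A Auxiliary results from literature

**Quadratic forms** (Hsu, Kakade and Zhang, 2012, Theorem 2.1). Under Assumption 4.1, for every real positive semidefinite $Q$ and $x>0$,
$$\mathbb P\Big(Z^\top QZ>K^2\big(\operatorname{tr}Q+2\sqrt{x\operatorname{tr}Q^2}+2\|Q\|x\big)\Big)\le e^{-x}.$$
For a complex matrix $A$, polar decomposition gives $|Z^\top AZ|\le Z^\top QZ$ with $Q=\frac12\operatorname{Re}\{(A^*A)^{1/2}+(AA^*)^{1/2}\}$. Here $\operatorname{tr}Q=\|A\|_*$ and $\|Q\|\le\|A\|$. Hence
$$\mathbb P\big(|Z^\top AZ|>K^2(2\|A\|_*+3\|A\|x)\big)\le e^{-x}.\tag{A.1}$$
In particular, for every $s\ge1$ and every complex $U$ with $d$ columns,
$$\|Z^\top AZ\|_s\le C(K,s)\|A\|_*,\qquad\big\||UZ|\big\|_s\le C(K,s)\|U\|_F.\tag{A.2}$$

**Burkholder's inequality** (see Pinelis, 1994). For martingale differences $D_t$ in a Hilbert space and $s\ge2$,
$$\Big\|\max_{t'}\Big|\sum_{t\le t'}D_t\Big|\Big\|_s\le C(s)\Big(\sum_t\big\||D_t|\big\|_s^2\Big)^{1/2}.\tag{A.3}$$

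## B Auxiliary proofs

### B.1 Proof of Lemma 7.1

We insert the observations one at a time. Let
$$S_t=\Sigma+\frac1n\sum_{i\le t}(w_iX_iX_i^\top-\Sigma),$$
so that $S_0=\Sigma$ and $S_n=\widetilde\Sigma$. Write $Z_t=\Sigma^{-1/2}X_t$, and let $\mathbb E_t$ denote expectation given $(X_i,w_i)_{i\le t}$.

For a matrix $G$, define
$$A=\Sigma^{1/2}G\Sigma^{1/2},\qquad B=(\Sigma+\ell I)^{1/2}G\Sigma^{1/2},\qquad[G]=\frac{\|B\|_F}{\sqrt n}+\frac{\|A\|_*}{n}.$$
Then $[\cdot]$ is a norm, $\|A\|_F\le\|B\|_F$, and $\ell\|G\Sigma^{1/2}\|_F^2\le\|B\|_F^2$. Since $\Delta_j\le\lambda_j+\ell$, on $\mathcal C$ we have
$$[R(z)]\le\sqrt\vartheta+\vartheta\le2\sqrt\vartheta.$$

Let $\eta\le1/(80K^2)$ be a small constant. It will be fixed in terms of $K$ and $p$ by the two absorption arguments in Steps 4 and 6, whose constants do not depend on $\eta$. We take $c(K,p)$ so small that $2\sqrt\vartheta\le\eta$.

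**Step 1: A stopped process.** We construct matrices $G_t(z)$ and decreasing events $\mathcal A_t$ such that, on $\mathcal A_t$,
$$G_t(z)=(z-S_t)^{-1}\quad\text{and}\quad[G_t(z)]\le\eta\qquad\text{for all }z\in\mathcal C.$$
Start with $G_0=R$, and let $\mathcal A_0$ be the sure event.

On $\mathcal A_{t-1}$, let $A$ and $B$ correspond to $G_{t-1}(z)$. Since $\|A\|\le\eta\sqrt n$, the matrix $J=(I+A/n)^{-1}$ exists and $\|J\|\le2$. Put
$$F=G_{t-1}\Sigma^{1/2}J,\qquad U=BJ,\qquad V=AJ,\qquad q(z)=Z_t^\top VZ_t/n.$$
These depend on $t$ and $z$, and they satisfy
$$\|U\|_F,\ \|V\|_F\le2\eta\sqrt n,\qquad\|V\|_*\le2\eta n,\qquad\ell\|F\|_F^2\le4\eta^2n.\tag{B.1}$$
Let $\mathcal E_t=\{\sup_{z\in\mathcal C}|q(z)|\le1/4\}$. This event does not involve $w_t$.

The symmetric matrix $G^\circ=(z-S_{t-1}+\Sigma/n)^{-1}$ exists and satisfies
$$G^\circ\Sigma^{1/2}=F,\qquad G_{t-1}-G^\circ=F(I+A/n)F^\top/n.$$
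On $\mathcal E_t$, the Sherman–Morrison formula gives
$$(z-S_t)^{-1}=G^\circ+\gamma\,FZ_tZ_t^\top F^\top/n,\qquad\gamma=\frac{w_t}{1-w_tq},\qquad|\gamma|\le4.$$
Define $G_t=(z-S_t)^{-1}$ on $\mathcal A_{t-1}\cap\mathcal E_t$, and $G_t=G_{t-1}$ elsewhere. Set
$$\mathcal A_t=\mathcal A_{t-1}\cap\mathcal E_t\cap\{\sup\nolimits_{\mathcal C}[G_t]\le\eta\},\qquad\mathcal G=\mathcal A_n.$$
Off $\mathcal A_{t-1}$, set $F,U,V$ and the matrix $\Xi_t$ below equal to zero. Then
$$G_t-G_{t-1}=\frac1nF\,\Xi_tF^\top,\qquad\Xi_t(z)=\mathbf 1_{\mathcal E_t}\big(\gamma Z_tZ_t^\top-I-A/n\big).\tag{B.2}$$
We also allow $z=\infty$, with $G_t=0$, $q=0$ and $\gamma=w_t$.

To prove (i), pass from $S_{t-1}$ to $S_t$ by continuously subtracting $\Sigma/n$ and then continuously adding $w_tX_tX_t^\top/n$. Along these two segments the characteristic polynomial is multiplied by $\det(I+yA/n)$ and by $1-yw_tq$, where $0\le y\le1$. On $\mathcal G$, neither factor vanishes on $\mathcal C$. Hence no eigenvalue crosses $\mathcal C$.

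**Step 2: The event $\mathcal E_t$ is very likely.** Work conditionally on the past, on $\mathcal A_{t-1}$. For fixed $z$, (A.1) with $x=\sqrt n$ and (B.1) show that $|q(z)|\le10K^2\eta\le1/8$, except with probability $e^{-\sqrt n}$. This suffices when $\mathcal C=\{0\}$.

Otherwise, note that $q=X_t^\top G^\circ X_t/n$, so $|dq/dz|\le|FZ_t|^2/n$. By (A.2) and (B.1), $\mathbb E_{t-1}|dq/dz|^2\lesssim\ell^{-2}$. Divide each circle into $M=n^{p+2}$ equal arcs. The squared oscillation of $q$ on every arc is at most
$$\frac{4\pi\ell}{M}\int_{\mathcal C}\Big|\frac{dq}{dz}\Big|^2|dz|,$$
whose conditional mean is $\lesssim1/M$. A union bound over the endpoints and Markov's inequality give
$$\mathbb E_{t-1}\mathbf 1_{\mathcal E_t^c}\lesssim Me^{-\sqrt n}+1/M\lesssim n^{-p-2}.\tag{B.3}$$

**Step 3: Bounds for sums.** Let $a_t\ge0$ be predictable. Say that an adapted sequence $H_t=\xi_tZ_tZ_t^\top+D_t$ has *size* $a_t$ if
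$$\big(\mathbb E_{t-1}|\xi_t|^{12p}\big)^{1/(12p)}\lesssim a_t,\qquad\|D_t\|\lesssim a_t,\qquad\|\mathbb E_{t-1}H_t\|\lesssim a_t/\sqrt n.$$
Let $L_t,L_t'$ be predictable matrices, let $2\le s\le4p$, and put $\Phi=\max_t\big\|a_t\|L_t\|_F\|L_t'\|_F\big\|_s$. Then
$$\Big\|\max_{t'}\Big\|\sum_{t\le t'}L_tH_tL_t'^\top\Big\|_F\Big\|_s\lesssim\sqrt n\,\Phi,\qquad\Big\|\sum_t\|L_tH_tL_t'^\top\|_*\Big\|_s\lesssim n\Phi.\tag{B.4}$$
Indeed, the nuclear norm of a summand is at most
$$|\xi_t|\,|L_tZ_t|\,|L_t'Z_t|+\|D_t\|\,\|L_t\|_F\|L_t'\|_F.$$
Its $L^s$ norm is $\lesssim\Phi$ by conditional Hölder and (A.2), which proves the second bound. Each conditional mean has $L^s$ norm $\lesssim\Phi/\sqrt n$. Applying (A.3) to the centered summands proves the first bound.

*The sequence $\Xi_t(z)$ has size $1$.* The first two requirements are clear. For the third, integrate over $w_t$ first and use (3.1):
$$\mathbb E_{t-1}\Xi_t=-\mathbb E_{t-1}\big[\mathbf 1_{\mathcal E_t^c}(Z_tZ_t^\top-I)\big]-(\mathbb E_{t-1}\mathbf 1_{\mathcal E_t})\,A/n.$$
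The first term has norm $\lesssim1/n$, by (B.3) and Cauchy–Schwarz applied to its quadratic forms. The second has norm at most $\eta/\sqrt n$.

Now fix $z,z'\in\mathcal C\cup\{\infty\}$. In the rest of this step and in Step 4, primes on $A,B,J,U,V,q,\gamma,\Xi$ indicate values at $z'$. Put $x_t=[G_t(z)-G_t(z')]$.

*The sequence $\Xi_t-\Xi_t'$ has size $x_{t-1}$.* We have
$$\gamma-\gamma'=\gamma\gamma'(q-q'),\qquad V-V'=J(A-A')J'.$$
So (A.2) bounds the conditional moments of $\mathbf 1_{\mathcal E_t}(\gamma-\gamma')$ by a multiple of $\|A-A'\|_*/n\le x_{t-1}$. By (3.1), this scalar has mean zero given $Z_t$ and the past. The remaining term, $-\mathbf 1_{\mathcal E_t}(A-A')/n$, has norm at most $x_{t-1}/\sqrt n$.

**Step 4: Differences in $z$.** By (B.2), the increments of $B$ and $A$ are $U\Xi_tV^\top/n$ and $V\Xi_tV^\top/n$. Since $\|J-J'\|\le4\|A-A'\|/n$,
$$\|U-U'\|_F+\|V-V'\|_F\lesssim\sqrt n\,x_{t-1}.$$
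Decompose
$$U\Xi_tV^\top-U'\Xi_t'V'^\top=(U-U')\Xi_tV^\top+U'(\Xi_t-\Xi_t')V^\top+U'\Xi_t'(V-V')^\top,$$
and do the same with $V$ in place of $U$. In each term, the size times the two Frobenius norms is $\lesssim\eta n\,x_{t-1}$, by (B.1).

Use the first bound in (B.4) for $B$, and the second for $A$. This gives
$$\|\max_tx_t\|_{4p}\le x_0+C\eta\,\|\max_tx_t\|_{4p}.$$
The left side is finite, since the process is bounded before its last nonzero increment and that increment has all moments. For $\eta$ small enough,
$$\big\|\max_t[G_t(z)-G_t(z')]\big\|_{4p}\le2[R(z)-R(z')].\tag{B.5}$$
Taking $z'=\infty$ yields
$$\big\|\max_t[G_t(z)]\big\|_{4p}\le4\sqrt\vartheta.\tag{B.6}$$

**Step 5: The probability of $\mathcal G$.** On one of the circles, consider the measure
$$\nu(dz)=\frac1n\sum_j\frac{\lambda_j(\lambda_j+\ell)}{\Delta_j}\,\frac{|dz|}{|z-\lambda_j|^2}.$$
For any circle and any point $y$ off it, $\oint|z-y|^{-2}|dz|\le2\pi/\operatorname{dist}(y,\text{circle})$. So $\nu$ has total mass at most $2\pi\vartheta$.

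If an arc $\mathcal I$ joins $z$ to $z'$, then
$$\Big|\frac1{z-\lambda_j}-\frac1{z'-\lambda_j}\Big|\le\min\Big\{\frac2{\Delta_j},\ \int_{\mathcal I}\frac{|d\zeta|}{|\zeta-\lambda_j|^2}\Big\}.$$
Consequently
$$[R(z)-R(z')]\le\sqrt{2\nu(\mathcal I)}+\nu(\mathcal I)\lesssim\sqrt{\nu(\mathcal I)}.$$

For each $l\ge0$, divide the circle into $2^l$ nested arcs of equal $\nu$-mass. By (B.5), the largest increment between neighboring endpoints has $L^{4p}$ norm $\lesssim2^{l/(4p)}2^{-l/2}\sqrt\vartheta$. These bounds are summable in $l$. Chaining, continuity in $z$ and (B.6) give
$$\Big\|\max_t\sup_{z\in\mathcal C}[G_t(z)]\Big\|_{4p}\lesssim\sqrt\vartheta.$$
For $\mathcal C=\{0\}$ this is (B.6) itself. Markov's inequality, (B.3) and $\vartheta\ge1/n$ now give
$$\mathbb P(\mathcal G^c)\lesssim\vartheta^{2p}+n^{-p-1}\lesssim\vartheta^p.$$

**Step 6: Linearization.** Fix $z\in\mathcal C$ and let $Y_t=LG_t\Sigma^{1/2}$. Its increment is $(Y_{t-1}J)\,\Xi_tV^\top/n$. By (B.1) and (B.4),
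$$\big\|\max_t\|Y_t-Y_0\|_F\big\|_{4p}\le C\eta\,\big\|\max_t\|Y_t\|_F\big\|_{4p}.$$
The right side is finite as in Step 4. For $\eta$ small enough, it follows that $\big\|\max_t\|Y_t\|_F\big\|_{4p}\le2\|Y_0\|_F$.

Apply (B.4) again with $s=2p$. This time use $\|V\|_F\le2\sqrt n\,[G_{t-1}]$, Cauchy–Schwarz and (B.6). We obtain
$$\big\|\max_t\|Y_t-Y_0\|_F\big\|_{2p}\lesssim\sqrt\vartheta\,\|Y_0\|_F.$$
On $\mathcal A_{t-1}$ we have $LF=Y_{t-1}J$ and $\|J-I\|\le2\eta/\sqrt n\le\sqrt\vartheta$. Thus, at every step,
$$\big\|\mathbf 1_{\mathcal A_{t-1}}\|LF-Y_0\|_F\big\|_{2p}\lesssim\sqrt\vartheta\,\|Y_0\|_F.\tag{B.7}$$
The same holds for $L'$, with $Y_0'=L'R\Sigma^{1/2}$.

On $\mathcal G$ no step is stopped, so $LRERL'^\top=n^{-1}\sum_tY_0\,\Xi_t(\infty)\,Y_0'^\top$. By (B.2), the matrix in (ii) equals, on $\mathcal G$,
$$\frac1n\sum_t\Big\{(LF-Y_0)\,\Xi_t(z)\,(L'F)^\top+Y_0\,\Xi_t(z)\,(L'F-Y_0')^\top+Y_0\big(\Xi_t(z)-\Xi_t(\infty)\big)Y_0'^\top\Big\}.$$
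Each summand vanishes off $\mathcal A_{t-1}$. Apply (B.4) with $s=p$ to the three sums. For the first two, (B.7) and Cauchy–Schwarz give $\Phi\lesssim\sqrt\vartheta\,\|Y_0\|_F\|Y_0'\|_F$. The third has size $[G_{t-1}(z)]$, so (B.6) gives the same bound. This proves (ii). ∎

### B.2 Proof of Lemma 7.2

Let $\bar\psi=n^{-1}\sum_i\psi(X_i)$. By Lyapunov's theorem, $\bar\psi/\sigma\Rightarrow\mathcal N(0,1)$. The fourth moment condition also gives, in probability,
$$\frac{\sum_i\psi(X_i)^2}{n^2\sigma^2}\to1,\qquad\frac{\sum_i\psi(X_i)^4}{n^4\sigma^4}\to0.$$
The variables $\operatorname{Re}w_i-1$ are bounded and centered, and have variance one. Hence the conditional law of
$$\frac1{n\sigma}\sum_i(\operatorname{Re}w_i-1)\,\psi(X_i),$$
given the data and $u^\circ$, converges in probability to $\mathcal N(0,1)$.

By Markov's inequality, the remainder in (7.1) is also negligible conditionally. So the conditional distribution function of $(T^*-T-\bar\psi)/\sigma$ converges uniformly, in probability, to the standard normal one. The $N$ draws are conditionally independent, so their empirical distribution function has the same limit as $N\to\infty$.

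With $z_\beta$ the standard normal quantile, we conclude that
$$\widehat Q_\beta=T+\bar\psi+\sigma z_\beta+o_P(\sigma)\qquad\text{for each }\beta\in(0,1).$$
Taking $\beta=1/2$, $\alpha/2$ and $1-\alpha/2$ proves all the assertions. ∎
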